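\documentclass[a4paper]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Approximation of ASD connections and conformal capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Problem}[thm]{Problem}
\newtheorem*{rmk}{Remark}

\newcommand{\cf}{\emph{cf.} }
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\maketitle

\begin{abstract}
We determine how much topological charge is needed to approximate a local ASD connection by global instantons. On any closed oriented Riemannian 4-manifold, an ASD connection over an open set $U$ is approximated on a compact subset $K$ by instantons of large charge $k$, with error at most $\exp(-c\,(k/\capa(K,U))^{1/3})$. Here $\capa$ is the conformal capacity, and $c$ depends only on the structure group. For concentric balls in $S^4$ this is optimal up to the value of $c$. Thus ADHM matrices of size comparable to $\log^3(1/\epsilon)$ are sufficient, and in general necessary, to describe a local instanton to accuracy $\epsilon$.
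\end{abstract}

\section{Introduction}

We consider two opposite questions about an ASD connection defined on only part of a 4-manifold: how well it can be \textbf{approximated} by global instantons of a given charge, and what \textbf{obstructs} a better approximation.

The \textbf{ADHM construction} \cite{ADHM} describes instantons of charge $k$ on $S^4$ by $k\times k$ matrices. The \textbf{local Nahm transform} of Y.~Li \cite{Li} describes an ASD connection over a domain in $\R^4$ by operators on an infinite dimensional Bergman space. The two pictures are linked by Donaldson's analogue of the Runge theorem \cite{Donaldson}, according to which local instantons are limits of global ones of increasing charge. Li asks how this should be understood as an approximation of operators by finite ADHM data. The basic quantitative question is how large the matrices have to be.

Throughout, $X$ is a closed connected oriented 4-manifold with a smooth Riemannian metric, and $G$ is a compact simply connected simple Lie group with Lie algebra $\g$. The charge of a $G$-bundle over $X$ is normalised so that the basic instanton, placed in a highest root subgroup $SU(2)\subset G$, has charge 1. Let $U\subsetneq X$ be open, $K\subset U$ compact and nonempty, and $A$ a smooth ASD $G$-connection over $U$. We fix an integer $m\geq 1$, and define the \textbf{error of best approximation}
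\[
E_k(A)=\inf \norm{u^*I-A}_{C^m(K)}.
\]
The infimum is over all ASD connections $I$ of charge $k$ on $X$, and all bundle isomorphisms $u$ over a neighbourhood of $K$. Derivatives are taken with $\nabla_A$.

\begin{Problem}
Find the rate at which $E_k(A)$ tends to zero as $k\to\infty$.
\end{Problem}

The model is the approximation of a holomorphic function on $U\subset S^2$ by rational functions of degree $k$. A theorem of Walsh \cite{Walsh} says that the error on $K$ decays geometrically, at a rate given by the capacity of the condenser $(K,U)$. In dimension 4 the conformally invariant quantity is the \textbf{conformal capacity}
\[
\capa(K,U)=\inf_\psi \int_X|\nabla\psi|^4,
\]
where $\psi:X\to[0,1]$ is smooth, equal to 0 near $K$ and to 1 near $X\setminus U$. Our main result is

\begin{thm}\label{main}
(\textbf{Approximation}, \cf Chapter \ref{ChApprox}) There is an absolute constant $c>0$ such that, for all $X$, $G$, $K$, $U$, $A$ and $m$ as above,
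\[
\limsup_{k\to\infty}\frac{\log E_k(A)}{k^{1/3}}\leq-\frac{c}{\big(\dim G\cdot\capa(K,U)\big)^{1/3}}.
\]
\end{thm}

\begin{rmk}
The right hand side does not depend on $A$, and involves the metric only through the capacity. No analyticity, curvature or genericity assumption is made. When the capacity is zero, as for an ASD connection defined on the whole of $\R^4\subset S^4$, the right hand side is read as $-\infty$.
\end{rmk}

The second question is whether this can be improved. Write $\BB(R)\subset\R^4\subset S^4$ for the ball of radius $R$. For $K=\overline{\BB(1)}$ and $U=\BB(R)$ the capacity is $2\pi^2(\log R)^{-3}$, so the bound in Theorem \ref{main} is a negative multiple of $\log R$.

\begin{thm}\label{lower}
(\textbf{Optimality}, \cf Chapter \ref{ChLower}) Let $X$ be the round $S^4$, $G=SU(r)$, $K=\overline{\BB(1)}$ and $U=\BB(R)$, where $R>1$. There are ASD connections $A$ over $U$ with
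\[
\liminf_{k\to\infty}\frac{\log E_k(A)}{k^{1/3}}\geq-15\,r^{1/3}\log R.
\]
\end{thm}

So both the exponent $1/3$ and the power of the capacity are sharp. In the language of the ADHM construction, the two theorems give

\begin{cor}\label{size}
Let $k_A(\epsilon)$ be the least size of ADHM matrices whose instanton is $\epsilon$-close to $A$ on $\overline{\BB(1)}$. There are positive constants $c_r,C_r$ depending only on $r$ with the following property. For every ASD $SU(r)$-connection $A$ over $\BB(R)$, and all sufficiently small $\epsilon$,
\[
k_A(\epsilon)\leq C_r\left(\frac{\log(1/\epsilon)}{\log R}\right)^3.
\]
For some $A$ the reverse inequality holds for all small $\epsilon$, with $c_r$ in place of $C_r$.
\end{cor}

The proof of Theorem \ref{main} has three ingredients.
\begin{itemize}
\item Seen from a distance, a small instanton is a \textbf{dipole source} for the linearised ASD equation (\cf Chapter \ref{ChSmall}).
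\item Up to an error $e^{-n}$, only $O(n^3)$ moments of a distant source can be detected on $K$. This is a statement about the \textbf{spectrum of a Toeplitz operator} on a Bergman space. It holds uniformly for all connections, and lets us replace any such source by $O(n^3)$ dipoles (\cf Chapter \ref{ChSpectral}).
\item A \textbf{Newton iteration} on shrinking domains converts this linear statement into a nonlinear one, at the price of a constant factor in the charge (\cf Chapter \ref{ChApprox}).
\end{itemize}
Theorem \ref{lower} rests on a different fact: the ADHM moduli spaces are Ricci flat, so volume comparison limits the number of instantons which can be told apart.

The closest earlier result is Donaldson's qualitative theorem \cite{Donaldson}; see also \cite{MatsuoTsukamoto} for its use on cylinders. I know of no earlier rate of this kind, and of no earlier lower bound. The norms in Chapter \ref{ChAnalysis}, and the cancellation of self-dual curvature by many small instantons, come from Taubes \cite{Taubes} and Donaldson. Section \ref{SecFirst} reproves Donaldson's theorem by that method, in the form we need. The trace and determinant argument in Chapter \ref{ChSpectral} adapts the work of Colding--Minicozzi \cite{CM} and P.~Li \cite{PLi} on harmonic functions of polynomial growth. The reduction of the number of nodes is as in Tchakaloff's quadrature theorem \cite{Tchakaloff}. Lower bounds by metric entropy go back to Kolmogorov and Tikhomirov \cite{KT}.

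\begin{rmk}
We do not find the best constant $c$, and the lower bound is proved only on $S^4$. Our instantons are constructed by gluing. Operator theory dictates their charge, but this is not the purely operator theoretic proof of the Runge theorem asked for in \cite{Li}.
\end{rmk}

\section{The ASD equation at large charge}\label{ChAnalysis}

We need to correct approximate solutions which already contain a great many small instantons. In this Chapter the constants do not depend on the connection $B$ or on its charge, unless stated otherwise.

\subsection{The Weitzenb\"ock formula}

For a smooth $G$-connection $B$ over $X$, and an $\ad$-valued self-dual form $\omega$, the Weitzenb\"ock formula reads \cite{FU}
\begin{equation}\label{Weitz}
2d_B^+d_B^*\omega=L_B\omega+\{F_B^+,\omega\},\qquad L_B=\nabla_B^*\nabla_B+\mathcal R.
\end{equation}
Here $\mathcal R$ is a symmetric endomorphism of $\Lambda^+$ built from the curvature of $X$, and $\{\cdot,\cdot\}$ is an algebraic bilinear map. On the round $S^4$, $\mathcal R$ is a positive constant. With $\Delta$ the non-negative scalar Laplacian, Kato's inequality gives
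\begin{equation}\label{Kato}
\Delta|\omega|\leq|L_B\omega|+C|\omega|
\end{equation}
in the weak sense. We define the \textbf{spectral gap} $\mu(B)$ to be the minimum of 1 and the lowest eigenvalue of $L_B$. Following Taubes, we use the norms
\[
\norm{f}_*=\sup_{x\in X}\int_X\frac{|f(y)|}{\dist(x,y)^2}\,dy,\qquad
\norm{\omega}_B=\norm{\omega}_{L^\infty}+\norm{|\nabla_B\omega|^2}_*^{1/2}.
\]
By H\"older's inequality, $\norm f_{L^1}\leq C\norm f_*\leq C_p\norm f_{L^p}$ for $p>2$.

\begin{lem}\label{linear}
If $\mu(B)\geq\mu>0$, then $\norm{\omega}_B\leq C_\mu\norm{L_B\omega}_*$ for all smooth $\omega$. For arbitrary $B$, an eigenform $w$ of $L_B$ with eigenvalue at most 1 satisfies $\norm w_{L^\infty}\leq C\norm w_{L^2}$.
\end{lem}

\begin{proof}
Put $f=L_B\omega$. The Green function of $\Delta+1$ is bounded above and below by multiples of $\dist^{-2}$, so it lies in $L^{4/3}$. Thus (\ref{Kato}) implies
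\[
\norm\omega_{L^\infty}\leq C\norm f_*+C\norm{\omega}_{L^4}\leq C\norm f_*+C\norm\omega_{L^\infty}^{1/2}\norm\omega_{L^2}^{1/2}.
\]
For an eigenform $\norm f_*\leq C\norm w_{L^4}$, and the second claim follows. For the first, we have $\mu\norm\omega_{L^2}^2\leq C\norm f_*\norm\omega_{L^\infty}$, hence $\norm\omega_{L^\infty}\leq C_\mu\norm f_*$. The gradient is bounded by integrating
\[
(\Delta+1)|\omega|^2+2|\nabla_B\omega|^2=2\langle f-\mathcal R\omega,\omega\rangle+|\omega|^2
\]
against the Green function.
\end{proof}

\begin{lem}\label{gap}
If $B$, $B'$ are connections on the same bundle, and $\norm{B'-B}_{L^2}\leq1$, then $\mu(B')\geq\mu(B)-C\norm{B'-B}_{L^2}$.
\end{lem}

\begin{proof}
We may assume $\mu(B')<1$. Let $w$ be a lowest eigenform of $L_{B'}$ with unit $L^2$ norm. Then $\norm{w}_{L^\infty}$ and $\norm{\nabla_{B'}w}_{L^2}$ are bounded, and $\norm{\nabla_Bw-\nabla_{B'}w}_{L^2}\leq C\norm{B'-B}_{L^2}$. Use $w$ as a test form for $L_B$.
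\end{proof}

\subsection{Solving the equation}

By (\ref{Weitz}), the connection $B+2d_B^*\omega$ is ASD precisely if
\begin{equation}\label{nonlinear}
L_B\omega=-F_B^+-\{F_B^+,\omega\}-q(\nabla_B\omega,\nabla_B\omega),
\end{equation}
where $q$ is algebraic and bilinear. We recall a standard regularity theorem (\cf \cite{Giaquinta}, Chapters VI and VII). Consider a system with scalar elliptic principal part, whose right hand side is bounded by $C(1+|\nabla\omega|^2)$. Then weak $W^{1,2}$ solutions of sufficiently small oscillation satisfy interior $C^{1,\alpha}$ estimates. In particular, continuous $W^{1,2}$ solutions of (\ref{nonlinear}) are smooth.

\begin{prop}\label{solve}
Suppose $\mu(B)\geq\mu>0$, and $\eta=\norm{F_B^+}_*$ is small in terms of $\mu$. Then there is a smooth $\omega$ such that $I=B+2d_B^*\omega$ is ASD, and
\[
\norm\omega_B\leq C_\mu\eta,\qquad\norm{\omega+L_B^{-1}F_B^+}_B\leq C_\mu\eta^2,\qquad\mu(I)\geq\mu(B)-C_\mu\eta.
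\]
\end{prop}

\begin{proof}
We have $\norm{\{F_B^+,\omega\}}_*\leq C\eta\norm\omega_B$, and by Cauchy--Schwarz
\[
\norm{q(\nabla_B\omega,\nabla_B\omega')}_*\leq C\norm\omega_B\norm{\omega'}_B.
\]
By Lemma \ref{linear}, the Picard iteration for (\ref{nonlinear}) starting from zero is a contraction on a ball of radius $C_\mu\eta$. The iterates are smooth, so the limit is a continuous weak solution, hence smooth. The first two estimates are immediate, and the third follows from Lemma \ref{gap}.
\end{proof}

\begin{lem}\label{interior}
(Interior estimate) In Proposition \ref{solve}, suppose $B=A$ on a ball of radius $\delta\leq1$ inside a fixed compact subset of $U$. If $\norm\omega_{L^\infty}$ is small in terms of $A$, then on the ball of half the radius
\[
\norm{I-A}_{C^m}\leq C\delta^{-C}\big(\norm\omega_{L^2(\text{ball})}+\norm\omega_{L^\infty}^2\big),
\]
where $C$ depends on $A$ and $m$.
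\end{lem}

\begin{proof}
On the ball, $L_A\omega=-q(\nabla_A\omega,\nabla_A\omega)$. After rescaling to unit size, the regularity theorem bounds $\omega$ in $C^{1,\alpha}$ on a slightly smaller ball. The equation can then be read as a homogeneous linear equation with controlled coefficients. Bootstrapping gives $|\nabla_A^j\omega|\leq C_j\delta^{-j}\norm\omega_{L^\infty}$ on the ball of radius $3\delta/4$. So the quadratic term is bounded there in each $C^j$ by $C\delta^{-C}\norm\omega^2_{L^\infty}$, and the interior estimate for $L_A$ gives the result.
\end{proof}

\section{Small instantons}\label{ChSmall}

We describe the effect of a small instanton on the self-dual curvature, and use it to obtain a first approximation to $A$, with no control on the charge.

\subsection{Dipoles}

In the singular gauge, the basic ASD instanton of size $\lambda$ on $\R^4$ is
\[
a_\lambda=\frac{\lambda^2}{|x|^2(\lambda^2+|x|^2)}\,\iota_x\rho,\qquad\rho\in\Lambda^+\otimes\mathfrak{su}(2)\subset\Lambda^+\otimes\g,
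\]
where $\rho$ is the 't Hooft tensor, a multiple of an isometry $\Lambda^+\simeq\mathfrak{su}(2)$. We allow $\rho$ to be replaced by any $G$-conjugate, and call $p=\pi^2\lambda^2\rho$ a \textbf{dipole of size} $\lambda$. A rotation of $\Lambda^+$ has the same effect on $\rho$ as a conjugation. Hence dipoles are defined in each fibre of $\Lambda^+\otimes\ad$, and are preserved by parallel transport.

\begin{lem}\label{dipoles}
There are $\theta<1$, $\ell$ and $C$, depending only on $G$, such that for every nonzero $P\in\Lambda^+\otimes\g$:
\begin{enumerate}
\item There is a dipole $p$ with $|P-p|\leq\theta|P|$.
\item $P$ is a sum of at most $\ell$ dipoles $p_j$, with $\sum|p_j|\leq C|P|$.
\end{enumerate}
\end{lem}

\begin{proof}
The $G$-invariant subspaces of $\Lambda^+\otimes\g$ have the form $W\otimes\g$. As $\rho$ has rank 3, its orbit spans $\Lambda^+\otimes\g$. The orbit has barycentre zero, so no nonzero linear functional is non-negative on it. Thus the origin is interior to its convex hull. The first claim follows by compactness, and the second by Carath\'eodory's theorem.
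\end{proof}

\subsection{Inserting an instanton}

Fix a smooth radial function $\phi\geq0$ on $\R^4$, supported in $\{1/4\leq|x|\leq3/4\}$, with integral 1, and attaining its maximum on an open set. Put $\phi_h(x)=h^{-4}\phi(x/h)$. On a small geodesic ball $D_h(y)\subset X$ we use normal coordinates $x$, and extend tensors at $y$ by radial parallel transport.

\begin{lem}\label{insert}
(\textbf{Insertion}) Suppose $|F_B|\leq M$ on $D_h(y)$, where $M\geq1$ and $Mh^2\leq1$. Let $p$ be a dipole at $y$ of size $\lambda\leq h/16$. There is a smooth connection $B'$ whose charge is greater by one, on a bundle identified with the old one away from $y$, such that $B'=B$ outside $D_{3h/4}(y)$, and on the punctured ball
\begin{equation}\label{inserted}
F_{B'}^+=F_B^+-\phi_hp+e,\qquad|e|\leq C\Big(M+\frac{\lambda^2}{h^4}\Big)\frac{\lambda^2}{\lambda^2+|x|^2}.
\end{equation}
For $|x|\geq2\lambda$ we have
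\begin{equation}\label{tail}
|B'-B|\leq C\lambda^2|x|^{-3},\qquad|\nabla_B(B'-B)|\leq C\lambda^2|x|^{-4}.
\end{equation}
If several insertions are made in disjoint balls, with $\sum\lambda_i^2\leq1$, then
\begin{equation}\label{gapinsert}
\mu(B')\geq\mu(B)-C\Big(\sum\lambda_i^2\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
In the radial gauge $B$ has connection form $\Gamma$, with $|\Gamma|\leq CM|x|$. Let $\kappa(x)$ be the integral of $\phi_h$ over the Euclidean ball of radius $|x|$. Let $\gamma$ be a cutoff function, equal to 0 for $|x|\leq\lambda$ and to 1 for $|x|\geq2\lambda$. Define
\[
B'=\gamma\Gamma+a,\qquad a=(1-\kappa)a_\lambda.
\]
Near $y$ this is the basic instanton, so it extends smoothly on a bundle whose charge is greater by one. The bounds (\ref{tail}) are clear. The curvature of $a$ is
\[
F_a=(1-\kappa)F_{a_\lambda}-d\kappa\wedge a_\lambda-\kappa(1-\kappa)a_\lambda\wedge a_\lambda.
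\]
In the Euclidean metric $(d|x|\wedge\iota_x\rho)^+=|x|\rho/2$, and $d\kappa=2\pi^2|x|^3\phi_h\,d|x|$. Therefore
\[
(d\kappa\wedge a_\lambda)^+=\frac{|x|^2}{\lambda^2+|x|^2}\,\phi_hp.
\]
So the Euclidean self-dual part of $F_a$ is $-\phi_hp$, up to an error $O(\lambda^4h^{-6})$ supported in $\{h/4\leq|x|\leq3h/4\}$. The remaining contributions to $e$ are
\begin{itemize}
\item the change of metric, of size $C|x|^2|F_a|\leq C\lambda^2/(\lambda^2+|x|^2)$;
\item the cross term, of size $C|\Gamma||a|\leq CM\lambda^2/(\lambda^2+|x|^2)$;
\item the difference $F_{\gamma\Gamma}-F_\Gamma$, of size $CM$, supported in $\{|x|\leq2\lambda\}$.
\end{itemize}
This proves (\ref{inserted}).

For (\ref{gapinsert}), let $\beta$ be a cutoff function which vanishes on each $D_{2\lambda_i}(y_i)$ and equals 1 outside the balls $D_{4\lambda_i}(y_i)$, with $|\nabla^j\beta|\leq C\lambda_i^{-j}$ for $j=1,2$. The squared $L^2$ norms of $1-\beta$, $\nabla\beta$ and $\beta(B'-B)$ are at most $C\sum\lambda_i^2$. Now argue as in Lemma \ref{gap}, with the test form $\beta w$.
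\end{proof}

\begin{cor}\label{addone}
Let $I$ be ASD over $X$, with $\mu(I)>0$. There are ASD connections with positive spectral gap, whose charge is greater by one, and which are arbitrarily close to $I$ in $C^m(K)$.
\end{cor}

\begin{proof}
Make an insertion in a fixed small ball away from $K$, and let $\lambda\to0$. Then $\norm{F^+_{B'}}_{L^4}\to0$. Apply Proposition \ref{solve}, and Lemma \ref{interior} with $I$ in place of $A$.
\end{proof}

\subsection{The first approximation}\label{SecFirst}

Let $\Omega$ be an open set with smooth boundary and $\bar\Omega\subset U$. We begin by securing a spectral gap which survives any later change to the connection.

\begin{lem}\label{screen}
There are a closed set $Z\supset\bar\Omega$, a smooth connection $B_0$ over $X$, and $\mu_0>0$, such that $B_0=A$ on $\bar\Omega$, $F_{B_0}^+=0$ on $Z$, and every connection $B$ which agrees with $B_0$ over $Z$ has $\mu(B)\geq2\mu_0$.
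\end{lem}

\begin{proof}
Fix a compact handlebody $H$ in the open unit ball of $\R^4$, carrying a flat $G$-connection whose holonomy fixes no nonzero vector in $\g$. For small $\sigma$, choose a maximal family of disjoint balls of radius $\sigma$ in $X\setminus\bar\Omega$, and put a rescaled copy $H_i$ of $H$ in each. Let $Z_\sigma=\bar\Omega\cup\bigcup H_i$. Since $G$ is 2-connected, all $G$-bundles over $Z_\sigma$ are trivial. So $A$ and the flat connections extend to a smooth connection over $X$.

Let $B$ be any extension, on any bundle. As there are no parallel sections over $H$, rescaling gives
\[
\int_{H_i}|\omega|^2\leq C\sigma^2\int_{H_i}|\nabla_B\omega|^2.
\]
The concentric balls of radius $C\sigma$ cover $X\setminus\Omega$ with bounded overlap. The Poincar\'e inequality for the function $|\omega|$ on these balls, with Kato's inequality, yields
\begin{equation}\label{screening}
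\int_{X\setminus\Omega}|\omega|^2\leq C\sigma^2\int_X|\nabla_B\omega|^2.
\end{equation}

Suppose the Lemma fails. Then there are $\sigma_j\to0$, extensions $B_j$, and forms $\omega_j$ of unit $L^2$ norm with $\langle L_{B_j}\omega_j,\omega_j\rangle\leq1/j$. The norms $\norm{\nabla_{B_j}\omega_j}_{L^2}$ are bounded. After passing to a subsequence, $\omega_j|_\Omega$ converges to some $\omega$ weakly in $W^{1,2}(\Omega)$, and $|\omega_j|$ converges weakly in $W^{1,2}(X)$. By (\ref{screening}), the latter limit vanishes outside $\Omega$. So $\omega$ has unit $L^2$ norm and zero boundary value. By (\ref{Weitz}) and lower semicontinuity,
\[
2\int_\Omega|d_A^*\omega|^2=\int_\Omega|\nabla_A\omega|^2+\langle\mathcal R\omega,\omega\rangle\leq0.
\]
The extension of $\omega$ by zero thus solves $L_A\omega=0$ on $U$. It vanishes on an open subset of each component of $U$, so it is zero by unique continuation \cite{Aronszajn}. This is a contradiction.
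\end{proof}

\begin{prop}\label{first}
For any compact $K'\subset\Omega$, there are ASD connections $I$ over $X$ with $\mu(I)\geq\mu_0$, which are arbitrarily close to $A$ in $C^m(K')$.
\end{prop}

\begin{proof}
We claim there is $\theta'<1$, depending only on $G$ and $\phi$, with the following property. If $B$ agrees with $B_0$ over $Z$, then finitely many insertions outside $Z$ produce $B'$ with
\[
\norm{F_{B'}^+}_{L^4}\leq\theta'\norm{F_B^+}_{L^4}.
\]
Given the claim, we can make $\norm{F_B^+}_*$ as small as we like, while $B=A$ on $\Omega$ and $\mu(B)\geq2\mu_0$. Proposition \ref{solve} and Lemma \ref{interior} then finish the proof.

To prove the claim, write $f=F_B^+$, which we may assume is not identically zero. By Vitali's theorem, there are finitely many disjoint balls $D_{h_i}(y_i)\subset X\setminus Z$, with $h_i\leq h$, which cover $X\setminus Z$ up to measure $h$. Whenever $f(y_i)\neq0$, Lemma \ref{dipoles} gives a dipole $p_i$ with
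\[
|f(y_i)-(\max\phi_{h_i})p_i|\leq\theta|f(y_i)|.
\]
Its size satisfies $\lambda_i^2\leq C_Bh_i^4$, so for small $h$ we can insert it. By convexity, $|f(y_i)-\phi_{h_i}p_i|\leq|f(y_i)|$ on the whole ball. On a fixed fraction of the ball the bound improves by the factor $\theta$. Also $f=f(y_i)+O(h)$ on the ball, and the error in (\ref{inserted}) satisfies
\[
\int_{D_{h_i}(y_i)}|e|^4\leq C_B\lambda_i^4\leq C_Bh^4h_i^4.
\]
Summing over the balls and taking $h$ small proves the claim.
\end{proof}

\section{The spectral problem}\label{ChSpectral}

From now on we fix a function $\psi$ as in the definition of capacity, and write
\[
\En=\int_X|\nabla\psi|^4>0.
\]
For any connection $B$ over $X$ and $0<t<1$, we consider the \textbf{Bergman space}
\[
\mathcal H_t=\{u\in L^2(\{\psi>t\},\Lambda^+\otimes\ad):L_Bu=0\}.
\]
The fields produced by sources inside $\{\psi<t\}$ lie in this space. We show that only a small part of it can be seen from $\{\psi>t+\delta\}$. Nothing is assumed about the curvature of $B$.

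\subsection{Decay of the spectrum}

By (\ref{Kato}) and the mean value inequality for subsolutions, there are $r_0=r_0(X)>0$ and an absolute constant $C$ such that
\begin{equation}\label{meanvalue}
|u(x)|^2\leq Cd^{-4}\int_{D_d(x)}|u|^2,\qquad d\leq r_0,
\end{equation}
whenever $L_Bu=0$ on $D_d(x)$. Define Hermitian forms
\[
Q_s(u)=\int_{\{\psi>s\}}|u|^2.
\]
For $0<\delta<1$, the form $Q_{t+\delta}$ defines a non-negative \textbf{Toeplitz operator} on $\mathcal H_t$. It is compact by (\ref{meanvalue}).

\begin{prop}\label{spectrum}
(\textbf{Spectral decay}) There are an absolute constant $C_0$, and $J_0$ depending only on $X$ and $\psi$, such that for all integers $J\geq J_0$ this operator has at most
\[
N(J,\delta)=C_0\dim G\cdot\En\,J^3\delta^{-4}
\]
eigenvalues greater than $e^{-2J}$.
\end{prop}

\begin{proof}
Let $W\subset\mathcal H_t$ be spanned by the eigenvectors in question, and suppose $N=\dim W>0$. The forms $Q_s$ are positive definite on $W$ for $t\leq s\leq t+\delta$. Put $\tau=\delta/J$ and $s_j=t+j\tau$, and let $T_j$ be the trace on $W$ of $Q_{s_{j+1}}$ relative to $Q_{s_j}$.

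If $\psi(x)>s$ and $d$ is the distance from $x$ to $\{\psi\leq s\}$, then
\[
\psi(x)-s\leq|\nabla\psi(x)|\,d+\tfrac12\norm{\nabla^2\psi}_{L^\infty}d^2.
\]
The bundle has rank $3\dim G$. So by (\ref{meanvalue}), a $Q_s$-orthonormal basis $u_1,\ldots,u_N$ of $W$ satisfies
\[
\sum_i|u_i(x)|^2\leq C\dim G\left(\frac{|\nabla\psi(x)|^4}{(\psi(x)-s)^4}+\frac{C'}{(\psi(x)-s)^2}\right),
\]
where $C$ is absolute and $C'$ depends on $X$ and $\psi$. We take $s=s_j$, integrate over $\{\psi>s_j+\tau\}$, and sum over $0\leq j<J$. For each $x$, the sum of $(\psi(x)-s_j)^{-a}$ over those $j$ with $\psi(x)>s_j+\tau$ is at most $2\tau^{-a}$, for $a=2,4$. Hence
\[
\sum_{j}T_j\leq C\dim G\big(\En\tau^{-4}+C'\operatorname{Vol}(X)\tau^{-2}\big)\leq2C\dim G\cdot\En\tau^{-4},
\]
provided $J\geq J_0$. Now apply the inequality of arithmetic and geometric means twice:
\[
e^{-2J}<\left(\frac{\det Q_{t+\delta}}{\det Q_t}\right)^{1/N}\leq\prod_{j}\frac{T_j}{N}\leq\left(\frac{2C\dim G\cdot\En J^3}{N\delta^4}\right)^J.
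\]
This is the required bound on $N$.
\end{proof}

\begin{rmk}
The exponent 3 and the conformal energy $\En$ in Theorem \ref{main} both enter here.
\end{rmk}

\subsection{Quadrature}

\begin{cor}\label{quadrature}
Let $J\geq J_0$, and let $p_\alpha$ be finitely many dipoles at points $y_\alpha\in\{\psi\geq t+2\delta\}$. There are weights $c_\alpha\geq0$, of which at most $N(J,\delta)+1$ are nonzero, such that $\sum c_\alpha|p_\alpha|=\sum|p_\alpha|$, and for all $u\in\mathcal H_t$
\[
\Big|\sum_\alpha(1-c_\alpha)\langle p_\alpha,u(y_\alpha)\rangle\Big|\leq C\delta^{-2}e^{-J}\norm u_{\mathcal H_t}\sum_\alpha|p_\alpha|.
\]
The constant depends only on $X$ and $\psi$.
\end{cor}

\begin{proof}
Let $W$ be as in the last proof. Each dipole defines a vector
\[
\big(u\mapsto\langle p_\alpha,u(y_\alpha)\rangle,\ |p_\alpha|\big)\in W^*\oplus\R.
\]
By Carath\'eodory's theorem for cones, the sum of these vectors is a non-negative combination of at most $\dim W+1$ of them. This defines $c_\alpha$, and makes the left hand side vanish for $u\in W$. For $u\in W^\perp$ we have $Q_{t+\delta}(u)\leq e^{-2J}\norm u_{\mathcal H_t}^2$, so (\ref{meanvalue}) gives $|u(y_\alpha)|\leq C\delta^{-2}e^{-J}\norm u_{\mathcal H_t}$.
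\end{proof}

\section{The approximation theorem}\label{ChApprox}

Write $U_s=\{\psi<s\}$. The closure of $U_1$ is a compact subset of $U$. We choose $\Omega$ in Section \ref{SecFirst} to contain it, and this fixes $\mu_0$. We say $I$ is \textbf{$\epsilon$-close on $U_s$} if, under some bundle isomorphism over $U_s$, we have $\norm{I-A}_{C^m(U_s)}\leq\epsilon$.

\subsection{Improving an approximation}

\begin{prop}\label{step}
There are an absolute constant $C_1$, and $n_*$ depending on $X,G,A,\psi,m,\mu_0$, with the following property. Let
\[
n\geq n_*,\qquad\epsilon=e^{-n},\qquad\delta\geq1/n,\qquad\tfrac12\leq s-6\delta<s\leq1.
\]
Suppose $I$ is ASD over $X$, is $\epsilon$-close on $U_s$, and has $\mu(I)\geq\mu_0/2$. Then there is an ASD connection $I'$ over $X$ which is $\epsilon^{21/20}$-close on $U_{s-6\delta}$, such that $\mu(I')\geq\mu(I)-\epsilon^{1/3}$, and the charge increases by at most
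\[
C_1\dim G\cdot\En\,n^3\delta^{-4}.
\]
\end{prop}

\begin{proof}
In this proof $\lesssim$ denotes an inequality up to a factor $Cn^C$, where $C$ may depend on the same data as $n_*$. In particular $\delta^{-1}\lesssim1$. We always take $n$ sufficiently large.

\medskip
\emph{Step 1: the source.} Write $I=A+b$ on $U_s$. Let $\chi$ be a cutoff function of $\psi$, equal to 1 for $\psi\leq s-2\delta$ and to 0 for $\psi\geq s-\delta$. Put $B=I-\chi b$. Then $B=A$ on $U_{s-2\delta}$, and $f=F_B^+$ is supported in the shell
\[
S=\{s-2\delta\leq\psi\leq s-\delta\},\qquad\text{with }\norm f_{L^\infty}\lesssim\epsilon.
\]
On $U_s$ the difference $B-A$ is bounded in $C^1$, so $F_B$ is bounded independently of $n$. By Lemma \ref{gap}, $\mu(B)\geq\mu(I)-C\epsilon$.

We shall test against smooth forms $\xi$ of unit $L^2$ norm, compactly supported in $U_{s-5\delta}$. Put $u=L_B^{-1}\xi$. Then $\norm u_{L^2}\leq C$, and $u$ restricts to an element of $\mathcal H_{s-5\delta}$. Interior elliptic estimates give
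\begin{equation}\label{ubound}
|u|+|\nabla_Bu|\lesssim1\quad\text{on }S'=\{s-3\delta\leq\psi\leq s-\delta/2\}.
\end{equation}

\medskip
\emph{Step 2: the dipoles.} Put $h=\epsilon^{1/10}$, and let $\ell$ be as in Lemma \ref{dipoles}. Choose a maximal $10\ell h$-separated subset $\{z_\nu\}$ of $S$, and partition $S$ into cells $S_\nu$ lying within distance $10\ell h$ of $z_\nu$. Transport $f|_{S_\nu}$ radially to $z_\nu$, integrate, and write the result as a sum of at most $\ell$ dipoles. Transport these along a geodesic from $z_\nu$ to distinct points at distances $3h,6h,\ldots,3\ell h$.

We obtain dipoles $p_\alpha$ at points $y_\alpha$, such that the balls $D_h(y_\alpha)$ are disjoint and lie in $S'$. Their total norm is $\lesssim\epsilon$, and (\ref{ubound}) gives
\[
\Big|\langle f,u\rangle_{L^2}-\sum\langle p_\alpha,u(y_\alpha)\rangle\Big|\lesssim\epsilon h.
\]
Now apply Corollary \ref{quadrature}, with $t=s-5\delta$ and $J=\lceil n/10\rceil$. We are left with $N$ dipoles $p_i$, of sizes $\lambda_i$, at some of the same points $y_i$, such that
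\begin{equation}\label{nodes}
N\leq C_1\dim G\cdot\En\,n^3\delta^{-4}\lesssim1,\qquad\sum\lambda_i^2\lesssim\epsilon,
\end{equation}
and, for every $\xi$,
\begin{equation}\label{moments}
\Big|\langle f,u\rangle_{L^2}-\sum\langle p_i,u(y_i)\rangle\Big|\lesssim\epsilon^{11/10}.
\end{equation}

\medskip
\emph{Step 3: the new instanton.} Since $\lambda_i^2\leq h^4$, we may insert these dipoles in the balls $D_h(y_i)$. We get a connection $B'$, equal to $A$ on $U_{s-3\delta}$, with
\[
F_{B'}^+=f-\sum\phi_hp_i+\sum e_i,\qquad|e_i|\leq\frac{C\lambda_i^2}{\lambda_i^2+|x|^2}\ \text{ on }D_h(y_i).
\]
We have $\norm{\phi_hp_i}_*\leq C\lambda_i^2h^{-2}$ and $\norm{e_i}_*\leq C\norm{e_i}_{L^{8/3}}\leq C\lambda_i^{3/2}$. By (\ref{nodes}),
\[
\norm{F_{B'}^+}_*\lesssim\epsilon^{3/4}.
\]
By (\ref{gapinsert}), the insertions lower the spectral gap by $\lesssim\epsilon^{1/2}$. So Proposition \ref{solve} gives an ASD connection $I'=B'+2d_{B'}^*\omega$, with the required gap and charge. Writing $\omega_1=-L_{B'}^{-1}F_{B'}^+$, we have
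\begin{equation}\label{omegabound}
\norm\omega_{L^\infty}+\norm{\omega_1}_{L^\infty}\lesssim\epsilon^{3/4},\qquad\norm{\omega-\omega_1}_{L^\infty}\lesssim\epsilon^{3/2}.
\end{equation}

\medskip
\emph{Step 4: cancellation in the interior.} Let $\beta$ be the cutoff function from the proof of Lemma \ref{insert}. Then $\beta u$ is a smooth section of the new bundle. Outside the balls $D_h(y_i)$ we have $L_{B'}(\beta u)=\xi$, while $\xi$ vanishes on the balls. Hence
\begin{equation}\label{duality}
\langle\omega_1,\xi\rangle_{L^2}=-\langle F_{B'}^+,\beta u\rangle_{L^2}-\sum_i\int_{D_h(y_i)}\langle\omega_1,L_{B'}(\beta u)\rangle.
\end{equation}
On the $i$th ball $L_Bu=0$. So (\ref{tail}) and (\ref{ubound}) show that $|L_{B'}(\beta u)|\lesssim\lambda_i^2|x|^{-4}$ for $|x|\geq2\lambda_i$, and it vanishes for smaller $|x|$. Its $L^1$ norm is thus $\lesssim\lambda_i^2\log(h/\lambda_i)\lesssim\lambda_i^{3/2}$. By (\ref{nodes}) and (\ref{omegabound}), the last term in (\ref{duality}) is $\lesssim\epsilon^{3/2}$.

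For the other term, we note that $\beta=1$ on the support of each $\phi_hp_i$, and
\[
|\langle f,(1-\beta)u\rangle_{L^2}|\lesssim\epsilon\sum\lambda_i^4,\qquad|\langle e_i,\beta u\rangle_{L^2}|\lesssim\lambda_i^2h^2,
\]
\[
|\langle\phi_hp_i,u\rangle_{L^2}-\langle p_i,u(y_i)\rangle|\lesssim\lambda_i^2h.
\]
Together with (\ref{moments}), these give $|\langle F^+_{B'},\beta u\rangle_{L^2}|\lesssim\epsilon^{11/10}$. Since $\xi$ is arbitrary, (\ref{duality}) and (\ref{omegabound}) imply
\[
\norm\omega_{L^2(U_{s-5\delta})}\lesssim\epsilon^{11/10}.
\]
Finally we apply Lemma \ref{interior} on balls of radius comparable to $\delta$, to get
\[
\norm{I'-A}_{C^m(U_{s-6\delta})}\lesssim\epsilon^{11/10}+\epsilon^{3/2}.
\]
For large $n$ this is at most $\epsilon^{21/20}$.
\end{proof}

\subsection{The iteration}

Each step raises the charge and shrinks the domain. The early steps need room because the error is not yet very small, and the late steps need room because they carry most of the charge. We therefore give most of the room to the two ends.

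\begin{proof}[Proof of Theorem \ref{main}]
We enlarge $n_*$ so that, for all $j\geq0$,
\[
n_*\Big(\frac{21}{20}\Big)^j\geq50(j+1)^2,\qquad\text{and}\qquad\sum_{i\geq0}\exp\Big(-\frac{n_*}{3}\Big(\frac{21}{20}\Big)^i\Big)\leq\frac{\mu_0}2.
\]
By Proposition \ref{first}, there is an ASD connection $I_0$ with $\mu(I_0)\geq\mu_0$, which is $\exp(-21n_*/20)$-close on $U_1$. Let $k_0$ be its charge.

Given any $n\geq n_*$, choose the integer $T\geq0$ so that the numbers $n_j=n(20/21)^{T-j}$ satisfy $n_*\leq n_0<21n_*/20$. For $0\leq j<T$ put
\[
\delta_j=\frac1{50}\max\left\{\frac1{(j+1)^2},\ \frac1{(T-j)^2}\right\}.
\]
Then $\delta_j\geq1/n_j$ and $6\sum\delta_j<1/2$. So we can apply Proposition \ref{step} successively with the parameters $(n_j,\delta_j)$, starting from $I_0$ and $s=1$. The spectral gap stays at least $\mu_0/2$. We end with an ASD connection which is $e^{-n}$-close on $U_{1/2}\supset K$, and whose charge is at most
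\[
k_0+C_1\dim G\cdot\En\,n^3\sum_{i\geq1}50^4\,i^8\Big(\frac{20}{21}\Big)^{3i}=k_0+C_2\dim G\cdot\En\,n^3.
\]
Here $C_2$ is absolute, and $k_0$ is independent of $n$. By Corollary \ref{addone}, $E_k(A)\leq e^{-n}$ for every $k\geq k_0+C_2\dim G\cdot\En\,n^3$. Therefore
\[
\limsup_{k\to\infty}k^{-1/3}\log E_k(A)\leq-(C_2\dim G\cdot\En)^{-1/3}.
\]
Taking the infimum over $\psi$ proves the theorem.
\end{proof}

\section{The lower bound}\label{ChLower}

We now take $X=S^4$ and $G=SU(r)$. The idea is to compare the number of local instantons with the number of global ones, both counted to accuracy $\epsilon$. It is not enough to know that the moduli space has dimension at most $4rk$, since a space of low dimension can still be very dense. The extra information comes from its hyperk\"ahler geometry.

\subsection{ADHM perspective}

We recall the facts we need. The ADHM data $z$ consist of four Hermitian $k\times k$ matrices $a_\mu$, and a $2k\times r$ complex matrix $w$. They determine a $(2k+r)\times2k$ matrix $T(x)$, which is linear in $(x,z)$ jointly. The ADHM equation $\Phi(z)=0$ is the vanishing of the hyperk\"ahler moment map for $U(k)$. It says that
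\[
T(x)^\dagger T(x)=\Big(\sum_\mu(a_\mu-x_\mu)^2+Q\Big)\otimes1_2,
\]
where $Q\geq0$, and $\tr Q$ is a fixed positive multiple of $|w|^2$. A solution is \textbf{regular} if the matrix in brackets has an inverse $f(x)$ for every $x\in\R^4$. Framed instantons of charge $k$ correspond to regular solutions modulo $U(k)$ \cite{ADHM,DK}. We use the following standard results.
\begin{itemize}
\item[(a)] With $\Pi=1-TfT^\dagger$, the curvature is
\[
F_{\mu\nu}=\Pi\big(\partial_\mu T\,f\,\partial_\nu T^\dagger-\partial_\nu T\,f\,\partial_\mu T^\dagger\big)\Pi.
\]
\item[(b)] The second moment $\int_{\R^4}|x|^2|F|^2$ is comparable to $|z|^2$, with absolute constants \cite{Maciocia}.
\item[(c)] The operator norm of $f(x)$ is the maximum of $\int|s(y)|^2|x-y|^{-2}dy$, over the solutions $s$ of the coupled Dirac equation with unit $L^2$ norm. This is the identity $s_i^\dagger s_j=\frac{1}{4\pi^2}\Delta f_{ij}$ for an orthonormal basis of Dirac fields \cite{CG,DHKM}.
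\item[(d)] The regular solutions form a connected set, along which $\Phi$ is a submersion. For nonzero central $\zeta$, the quotient $M_\zeta=\Phi^{-1}(\zeta)/U(k)$ is a complete smooth hyperk\"ahler manifold of dimension $4rk$ \cite{Nakajima}.
\end{itemize}

\begin{lem}\label{packing}
Let $0<\epsilon\leq\Lambda$, and let $z_1,\ldots,z_N$ be regular solutions of norm at most $\Lambda$, whose $U(k)$-orbits are at Euclidean distance at least $\epsilon$ from each other. Then $N\leq(28\Lambda/\epsilon)^{4rk}$.
\end{lem}

\begin{proof}
The regular solutions form a connected cone. So each $z_i$ can be joined to $z_1$ inside it by a path of length less than $3\Lambda$: go radially almost to the vertex, follow a scaled down copy of any connecting path, and come out radially.

Since $\Phi$ is a submersion along these finitely many paths, we can move them into $\Phi^{-1}(\zeta)$ for a small nonzero central $\zeta$, with an arbitrarily small change in position and length. The distance in $M_\zeta$ is at least the Euclidean distance between orbits. We obtain $N$ points of $M_\zeta$, all within $3\Lambda$ of the first, which are the centres of disjoint balls of radius $\epsilon/4$.

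These small balls lie in a ball of radius $3\Lambda+\epsilon/4$, which is itself contained in the ball of radius $7\Lambda$ about any of the $N$ points. As $M_\zeta$ is complete and Ricci flat, the Bishop--Gromov inequality shows that each small ball occupies at least the fraction $(\epsilon/28\Lambda)^{4rk}$ of that volume.
\end{proof}

\subsection{Counting global instantons}

For an ASD connection $A$ over a domain in $\R^4$, write the curvature as $(F_1,F_2,F_3)$ in a constant orthonormal basis of $\Lambda^-$. We measure $A$ by the gauge invariant matrix valued function
\[
\Theta(A)=\big(\langle F_i,F_j\rangle\big)_{1\leq i,j\leq3}.
\]

\begin{prop}\label{entropy}
(\textbf{Metric entropy}) Fix $M\geq1$ and $R>1$. Consider the instantons $I$ of charge $k\geq2$ on $S^4$ with $|F_I|\leq M$ on $\BB(1)$. For $0<\epsilon\leq1$, the functions $\Theta(I)$ can be covered by $(k^C/\epsilon)^{4rk}$ sets of diameter at most $\epsilon$ in $C^0(\overline{\BB(1/R)})$. The constant $C$ depends only on $r$, $M$ and $R$.
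\end{prop}

\begin{proof}
We first choose a good point at infinity. Fix $Ck$ disjoint balls of radius $ck^{-1/4}$, with centres in $\{3\leq|x|\leq4\}$. The energy of $I$ is a fixed multiple of $k$. So if $C$ is large, one of the balls, with centre $y$ say, has energy below the threshold of the $\epsilon$-regularity theorem \cite{DK}. Then $|F_I|\leq Ck^{1/2}$ on the ball of half the radius, and consequently
\[
\int_{\R^4}|x-y|^{-2}|F_I|^2\leq Ck^{3/2}.
\]
There are only $Ck$ choices of $y$, so we may treat one at a time.

Apply the inversion in the unit sphere about $y$, followed by a reflection and a translation sending $y$ to the origin. This conformal map has bounded distortion on $\BB(1)$, so it is enough to count in the new coordinates. By (b), the ADHM data of the transformed instanton have norm at most $Ck^{3/4}$.

Let $x$ be in the image of $\overline{\BB(1/R)}$. The curvature is bounded on a ball of definite size around $x$. By the Weitzenb\"ock formula and the mean value inequality, Dirac fields of unit $L^2$ norm are uniformly bounded on a smaller ball. So (c) gives $\norm{f(x)}\leq C$.

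Now let $z,z'$ be the data of two such instantons. From $f-f'=f(f'^{-1}-f^{-1})f'$ and (a), we get
\[
|\Theta(z)(x)-\Theta(z')(x)|\leq k^C|z-z'|.
\]
Since $\Theta$ is $U(k)$-invariant, we may replace $|z-z'|$ by the distance between orbits. Choose among our data a maximal family of orbits which are $\frac12k^{-C}\eps$-separated, and apply Lemma \ref{packing}.
\end{proof}

\subsection{An example: random abelian connections}

Let $\mathcal P_d$ be the space of real closed ASD 2-forms on $\R^4$ whose coefficients are homogeneous polynomials of degree $d$. It contains $i\partial\bar\partial\varphi$ for every real homogeneous harmonic polynomial $\varphi$ of degree $d+2$. There are $(d+3)^2$ such polynomials up to linear dependence, and the pluriharmonic ones form a subspace of dimension $2(d+3)$. So we can choose $L^2(S^3)$-orthonormal elements
\[
\eta_{d,j}\in\mathcal P_d,\qquad1\leq j\leq(d+1)(d+3).
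\]
Their coefficients are harmonic. Hence they are orthogonal on spheres for different $d$, and $|\eta_{d,j}(x)|\leq C(d+1)|x|^d$.

Fix a constant ASD form $F_0$ of unit norm. Let $\vartheta_{d,j}$ be independent random variables, uniformly distributed in $[-1,1]$, and put
\[
F_\vartheta=F_0+c\sum_{d\geq1}\sum_j\frac{\vartheta_{d,j}}{(d+1)^6R^d}\,\eta_{d,j}.
\]
The series converges uniformly on $\BB(R)$, and we choose $c>0$ so that $|F_\vartheta-F_0|\leq1/2$ for every $\vartheta$. Tensoring a primitive of $F_\vartheta$ with a fixed unit vector of $\mathfrak{su}(r)$ gives an ASD connection $A_\vartheta$ over $\BB(R)$.

\begin{proof}[Proof of Theorem \ref{lower}]
We show that $A_\vartheta$ has the required property almost surely. We have $\Theta(A_\vartheta)=F_\vartheta\otimes F_\vartheta$, and $|F_\vartheta+F_{\vartheta'}|\geq1$. So pointwise
\[
|F_\vartheta-F_{\vartheta'}|\leq C|\Theta(A_\vartheta)-\Theta(A_{\vartheta'})|.
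\]
By orthogonality on the sphere of radius $1/R$,
\begin{equation}\label{coefficients}
|\vartheta_{d,j}-\vartheta'_{d,j}|\leq C(d+1)^6R^{2d}\norm{\Theta(A_\vartheta)-\Theta(A_{\vartheta'})}_{C^0(\overline{\BB(1/R)})}.
\end{equation}

Given $k$, put
\[
n=\lceil(48rk)^{1/3}\rceil,\qquad\epsilon=R^{-4n}.
\]
The number of coefficients with $1\leq d\leq n$ is at least $n^3/3\geq16rk$. If $\Theta(A_\vartheta)$ is confined to a set of diameter $C\epsilon$, then (\ref{coefficients}) confines each of these coefficients to an interval of length $Cn^6\epsilon^{1/2}$. For large $k$ this length is at most $\epsilon^{1/3}$. Such an event therefore has probability at most $\epsilon^{16rk/3}$.

Suppose $E_k(A_\vartheta)<\epsilon$. Since $m\geq1$, there is an instanton $I$ of charge $k$ with uniformly bounded curvature on $\BB(1)$, such that $|\Theta(I)-\Theta(A_\vartheta)|\leq C\epsilon$ there. By Proposition \ref{entropy}, $\Theta(A_\vartheta)$ lies in one of at most $(k^C/\epsilon)^{4rk}$ fixed sets of diameter $C\epsilon$. For large $k$ this number is at most $\epsilon^{-5rk}$.

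So the event $E_k(A_\vartheta)<\epsilon$ is contained in an event of probability at most $\epsilon^{rk/3}$. These probabilities are summable in $k$. By the Borel--Cantelli lemma, almost surely $E_k(A_\vartheta)\geq R^{-4n}$ for all large $k$. As $4\cdot48^{1/3}<15$, the theorem follows.
\end{proof}

Every connection on the round $S^4$ has positive spectral gap, so by Corollary \ref{addone} the sequence $E_k(A)$ is non-increasing in $k\geq0$. Corollary \ref{size} now follows from Theorems \ref{main} and \ref{lower}.

\end{document}
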